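# Affine diffusions on arbitrary state spaces and the rigidity of rough Wishart processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the covariance structures of affine diffusions, and the convex hulls of their state spaces, with no assumption on the geometry. All of them are built from a Euclidean Jordan algebra and one of its representations. We then determine which nondegenerate ones survive when the dynamics are convolved with a fractional kernel. For $H<1/2$ only those on $\mathbb R_+^p\times\mathbb R^l$ survive, and for $H>1/2$ only those with constant covariance. In particular, there is no rough affine Wishart process, whatever the drift. Finally, we show that the determinant formula for the fractional Volterra Wishart process, in matrix size at least two and with $H\ne1/2$, defines a process only for an integer number of degrees of freedom.

## 1. Introduction

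Bru's Wishart process [8] is affine, and it exists for every real number $m\ge d-1$ of degrees of freedom. The Volterra Wishart process of Abi Jaber [1] and Cuchiero–Teichmann [12] is instead the square $XX^\top$ of a $d\times m$ Gaussian Volterra process. It can be rough. But, as noted in [1], it does not in general solve an affine Volterra equation, and it does not go beyond squares of Gaussians.

We show that both limitations are unavoidable. The first is a case of an older question, going back to [14, §12]: which sets carry an affine diffusion at all?

### Previous results

*State spaces.* Affine diffusions have been classified in the following settings:

- on $\mathbb R_+^p\times\mathbb R^l$, by Duffie, Filipović and Schachermayer [14];
- in dimension two, by Gouriéroux and Sufana [17];
- on polyhedra and quadrics, by Spreij and Veerman [21];
- on $\mathbb S^d_+$ and on irreducible symmetric cones, by Cuchiero et al. [9, 10], who also give an example on the dual Vinberg cone;
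- on compact sets, by Krühner and Larsson [19].

Each of these results fixes the dimension or the type of geometry in advance. On general state spaces, affine processes are known to be semimartingales with affine characteristics [11], but I know of no classification.

*Volterra equations.* Abi Jaber, Larsson and Pulido [4] construct rough affine processes on orthants. Abi Jaber, Alfonsi and Szulda [2] construct Wishart-type solutions for bounded kernels. They remark that unbounded kernels "seem to be ruled out", and that this motivated [1, 12].

*Degrees of freedom.* Eisenbaum and Kaspi [15] characterize the scalar Gaussian processes for which every $m>0$ is possible. Brändén [7] shows that no non-integer $m$ works for all covariances simultaneously. Neither result determines the possible $m$ for a given process whose square is not infinitely divisible.

### Setting

Let $a:\mathbb R^n\to\mathbb S^n$ be affine. Let $H\in(0,1)$, $\alpha=H+\frac12$ and $K(t)=t^{\alpha-1}/\Gamma(\alpha)$. We consider continuous weak solutions of
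$$X_t=g_0(t)+\int_0^tK(t-s)\,\big(b(X_s)\,ds+dM_s\big),\qquad d\langle M\rangle_t=a(X_t)\,dt, \tag{1}$$
where $M$ is a continuous local martingale. Necessarily $a(X_t)\succeq0$. A *drift* $b$ is any continuous function of linear growth; it need not be affine. The case $H=\frac12$ with constant $g_0$ is that of diffusions.

For affine functions $f,g$, define the affine function
$$f\circ g=\nabla f^\top a\,\nabla g .$$

### The normal form

Take the following finite-dimensional data, any of which may have dimension zero.

- A Euclidean Jordan algebra $J$ with unit $e$, associative inner product and open cone of squares $\Omega$ (see [16]).
- A real vector space $U$ and a linear map $\rho:J\to\operatorname{End}U$ with $\rho(e)=I$ and $\rho(j^2)=\rho(j)^2$.
- A nonempty open convex set $Z\subset\mathbb R^k$ containing no line.
- Symmetric bilinear forms $q_z$ on $U$, affine in $z$ and positive definite for $z\in Z$, for which every $\rho(j)$ is self-adjoint.

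Let $V_0=J\times U^*\times\mathbb R^k$, with points $(x,y,z)$. Define a covariance $a_0$ on $V_0$ as follows. Its rows in the $z$-coordinates vanish, and for $f=\langle x,j\rangle+y(u)$,
$$f\circ f=\langle x,j^2\rangle+y(\rho(j)u)+q_z(u,u). \tag{2}$$
For $z\in Z$ write $y=q_z(\eta,\cdot)$, and define $\Phi_z(y)\in J$ by $\langle\Phi_z(y),j\rangle=\frac14q_z(\eta,\rho(j)\eta)$. Completing the square gives
$$f\circ f=\langle x-\Phi_z(y),j^2\rangle+\big\|u+\tfrac12\rho(j)\eta\big\|_{q_z}^2. \tag{3}$$
Thus the set where $z\in Z$ and (2) is positive definite is the convex set
$$D_0=\{(x,y,z): z\in Z,\ x-\Phi_z(y)\in\Omega\}.$$
A pair $(E,a)$ is in **normal form** if
$$E=\overline{D_0}\times\mathbb R^l,\qquad a=\begin{pmatrix}a_0&B\\B^\top&a_1\end{pmatrix}\succeq0\ \text{ on }E,$$
where $B,a_1$ are affine functions on $V_0$ and the flow of each column of $B$ preserves $D_0$.

Symmetric cones arise when $U=0$ and $k=0$. The data $J=\mathbb S^d$, $U=\mathbb R^{d\times m}$ give $\{x\succeq yy^\top\}$, the state space of a Wishart process plus a Gaussian square. The data $J=\mathbb R$, $U=\mathbb R^2$, $Z=(0,\infty)^2$ give the dual Vinberg cone. The factor $\mathbb R^l$ carries variables such as log-prices.

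### New results

**Theorem 1.** Let $H=\frac12$. Let $S\subset\mathbb R^n$ be closed and not contained in a hyperplane, and let $E$ be its closed convex hull. Suppose that, for some drift, (1) has an $S$-valued solution for every constant $g_0\in S$.

Then $(E,a)$ is in normal form in suitable affine coordinates. If $a$ is invertible at some point of $S$, then $k=0$ and $S=E$.

Conversely, for every normal form there is a constant drift for which an $E$-valued solution exists from every point of $E$.

Given $(E,a)$, the possible drifts are described by the linear inequalities of [3]. (The polyhedral example in the arXiv version of [10] is not an exception to Theorem 1: the covariance stated there is indefinite at $(0,0,1)$.)

Now assume that $D=\{a\succ0\}$ is nonempty. Call $a$ **$H$-realizable** if (1) has a solution on some interval $[0,T]$, for some drift and some continuous $g_0$ with $g_0(0)\in D$ that is differentiable at one point of $(0,T)$ at least. Only one solution is required, and no state space is prescribed.

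**Theorem 2.**

1. For $H=\frac12$, $a$ is $H$-realizable if and only if $(\overline D,a)$ is affinely equivalent to a normal form with $k=0$.
2. For $H<\frac12$, $a$ is $H$-realizable if and only if there are affine coordinates $(x,w)\in\mathbb R^p\times\mathbb R^l$ and constants $\beta_{ir}$ with
$$D=(0,\infty)^p\times\mathbb R^l,\qquad x_i\circ x_j=\delta_{ij}x_i,\qquad x_i\circ w_r=\beta_{ir}x_i .$$
3. For $H>\frac12$, $a$ is $H$-realizable if and only if it is constant.

For $d\ge2$ the cone $\mathbb S^d_+$ is not polyhedral. So the Wishart covariance is not $H$-realizable for any $H\ne\frac12$.

For the last theorem, let $X$ be a centered Gaussian process in $\mathbb R^d$ on $[0,T]$, and let $g_0:[0,T]\to\mathbb R^{d\times p}$. Given $t_1,\dots,t_n$, let $C$ be the covariance matrix of $(X_{t_i})_i$ and let $\mathbf g$ stack the $g_0(t_i)$. Call $m>0$ **admissible** if some $\mathbb S^d_+$-valued process $V$ satisfies
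$$\mathbb E\,e^{-\sum_i\operatorname{tr}(u_iV_{t_i})}=\frac{\exp\big(-\operatorname{tr}(\mathbf g^\top u(I+2Cu)^{-1}\mathbf g)\big)}{\det(I+2Cu)^{m/2}} \tag{4}$$
for all times and all $u=\operatorname{diag}(u_1,\dots,u_n)$ with $u_i\in\mathbb S^d_+$. This is the finite-dimensional form of the Fredholm formula of [1], where $m=p$ is an integer.

**Theorem 3.** Let $X_t=\int_0^tK(t-s)\,dW_s$, with $W$ a standard $d$-dimensional Brownian motion, and let $g_0=0$. The admissible values of $m$ are:

| | $H<\frac12$ | $H=\frac12$ | $H>\frac12$ |
|---|---|---|---|
| $d=1$ | $(0,\infty)$ | $(0,\infty)$ | $\mathbb N$ |
| $d\ge2$ | $\mathbb N$ | $\mathbb N\cup(d-1,\infty)$ | $\mathbb N$ |

In the three cases marked $\mathbb N$, admissibility forces $m\in\mathbb N$ for every pair $(X,g_0)$ with the following local property.

**(F)** There are $t_0\in(0,T)$ and $c>0$ such that $X_{t_0}$ is nondegenerate and, for each column $g$ of $g_0$, the finite-dimensional laws of $c\,\varepsilon^{-H}(X+g)(t_0+\varepsilon\,\cdot)$, given $(X+g)(t_0)=0$, converge as $\varepsilon\to0$ to those of $d$-dimensional fractional Brownian motion of index $H$.

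The three entries $\mathbb N$ and the statement under (F) are new. The other entries follow from known results.

Jumps and matrix-valued kernels in (1) are not treated here. Section 2 uses the Koecher–Vinberg characteristic function, and it is guided by the structure theory of tube domains and cones in [18, 13]. The last step of Section 5 follows the idea of [7].

## 2. The covariance defines a Jordan algebra

**Proposition 4.** Let $E$ be closed and convex with nonempty interior, and let $a\succeq0$ on $E$. Then $(E,a)$ is affinely equivalent to a normal form if and only if:

**(T)** for every $\xi\in\mathbb R^n$, the flow of the vector field $a(\cdot)\xi$ preserves $E$.

*Proof.* Write $E=E_0\times\mathbb R^l$, where $E_0$ contains no line. An affine function that is nonnegative on a line is constant on it, so $a$ does not depend on the second factor. Condition (T) says exactly that the columns of the upper blocks $a_0,B$ of $a$ lie in the Lie algebra of the affine automorphism group of $E_0$. We may therefore assume $l=0$.

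**Normal forms satisfy (T).** By (2), the function $y(u)$ generates the flow
$$\dot\eta=u,\qquad\langle\dot x,j\rangle=\tfrac12q_z(\eta,\rho(j)u).$$
This keeps $x-\Phi_z(y)$ constant. The function $\langle x,j\rangle$ generates $\dot x=jx$, $\dot\eta=\frac12\rho(j)\eta$. Under this flow $v=x-\Phi_z(y)$ solves $\dot v=jv$, which preserves $\Omega$ [16, Ch. III]. Both flows fix $z$.

Now assume (T). Let $\mathcal A$ be the space of affine functions. For the rest of this section, products and powers in $\mathcal A$ refer to $\circ$, and $L_gf=gf$. Put
$$P=\{f\in\mathcal A:f\ge0\text{ on }E\}.$$
This closed convex cone is pointed, has nonempty interior and contains all squares. Let $\mathfrak g$ be the Lie algebra of its linear automorphism group. The map $e^{tL_g}$ is composition with the flow of $a\nabla g$, so $L_g\in\mathfrak g$ for every $g$.

**Step 1: the Jordan identity.** On $\operatorname{int}P$ define
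$$F(f)=\log\int_{P^*}e^{-\xi(f)}\,d\xi .$$
Its Hessian is a nondegenerate covariance matrix, so $F'$ is a local diffeomorphism. For $A\in\mathfrak g$, a change of variables gives $F'(f)[Af]=-\operatorname{tr}A$. Differentiating in $f$ yields
$$F''(f)[Af,h]=-F'(f)[Ah].$$

Call a symmetric bilinear map $Q:\mathcal A\times\mathcal A\to\mathcal A$ *tangent* if $Q(h,\cdot)\in\mathfrak g$ for all $h$. For such $Q$, the two identities above give
$$F''(f)[Q(f,f),h]=-F'(f)[Q(h,f)]=\operatorname{tr}Q(h,\cdot).$$
The right side does not depend on $f$. So $F'$ maps the vector field $Q(f,f)$ to a constant vector field. Consequently **any two tangent quadratic vector fields commute**.

The field $f^2$ is tangent. For fixed $g$, so is $2f(fg)-f^2g$, because its polarization is $Q(h,\cdot)=[L_h,L_g]+L_{hg}\in\mathfrak g$. The vanishing of their bracket is the polynomial identity
$$f^3g+2f(f(fg))=2f(f^2g)+f^2(fg),\qquad f^3:=ff^2. \tag{5}$$
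Taking $g=f$ gives $f^2f^2=ff^3$. Differentiating this in the direction $g$ gives
$$4f^2(fg)=f^3g+2f(f(fg))+f(f^2g).$$
Substituting (5), we obtain $f^2(fg)=f(f^2g)$. Thus $\mathcal A$ is a Jordan algebra.

**Step 2: its structure.** We use these standard facts about finite-dimensional real Jordan algebras [20, Ch. IV]. They are power-associative, and they satisfy
$$[L_{fg},L_h]+[L_{gh},L_f]+[L_{hf},L_g]=0. \tag{6}$$
There is an idempotent $e$, possibly zero, lifting the unit of the quotient by the nil radical. The eigenspaces of $L_e$ give a decomposition $\mathcal A=\mathcal A_1\oplus\mathcal A_{1/2}\oplus\mathcal A_0$. Here $\mathcal A_1$ is a subalgebra, $\mathcal A_1\mathcal A_{1/2}\subset\mathcal A_{1/2}$, and all elements of $\mathcal A_{1/2}\oplus\mathcal A_0$ are nilpotent.

Let $N=\{f:f^2=0\}$. Since $a\succeq0$ on $E$, the Cauchy–Schwarz inequality shows that $N=\{f:L_f=0\}$. So $N$ is a subspace of $\mathcal A_0$.

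Every nilpotent $f$ satisfies $f^2\in N$. Indeed, if $f^r=0$ with $r\ge4$, then $f^{\lceil r/2\rceil}\in N$. Hence $f^{\lceil r/2\rceil+1}=0$, and this exponent is smaller than $r$. Iterating gives $f^3=0$, so $(f^2)^2=0$.

Next, $\mathcal A_0=N$. The projection $\lim_{t\to\infty}e^{-tL_e}$ onto $\mathcal A_0$ maps $P$ into $P$, so $P\cap\mathcal A_0$ spans $\mathcal A_0$. For $f\in P\cap\mathcal A_0$ we have
$$e^{tL_f}f=f+tf^2\in P\quad\text{for all real }t.$$
Since $P$ is closed and pointed, $f^2=0$.

Put $J=\mathcal A_1$ and $U=\mathcal A_{1/2}$. If $\sum j_i^2=0$ in $J$, pointedness gives $j_i\in N\cap J=0$. Thus $J$ is formally real, hence Euclidean [16, Ch. VIII]. By polarization, $UU\subset N$.

Let $j\in J$ and $u,u'\in U$. Apply (6) for the triple $(j,j,u)$ to $e$, and for the triple $(e,j,u)$ to $u'$. This gives
$$j^2u=2j(ju),\qquad (ju)u'=u(ju').$$
So $\rho(j)=2L_j|_U$ satisfies $\rho(e)=I$ and $\rho(j^2)=\rho(j)^2$, and it is self-adjoint for the product $U\times U\to N$.

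**Step 3: the state space.** The constants lie in $N$. Choose a complement to them in $N$. Evaluation on $J$, on $U$ and on this complement gives affine coordinates $(x,y,z)\in J\times U^*\times\mathbb R^k$. Put $q_z(u,u')=(uu')(z)$. Then the covariance is (2).

Let $Z$ be the projection of $\operatorname{int}E$ to $\mathbb R^k$. It contains no line, because $N$ is spanned by functions that are nonnegative on $Z$. For $0\ne u\in U$ we have $u^2\in P\setminus\{0\}$. Hence $q_z$ is positive definite for $z\in Z$.

By (3) and the self-duality of $\Omega$, we have $x-\Phi_z(y)\in\overline\Omega$ on $\operatorname{int}E$. By openness, $\operatorname{int}E\subset D_0$.

Conversely, fix $z\in Z$. The fibre of $D_0$ over $z$ is connected. By (3), the fields $a\xi$ span its tangent space at every point. Their flows preserve both $\operatorname{int}E$ and its complement. So $\operatorname{int}E$ meets the fibre in a nonempty set that is both open and closed. Hence $\operatorname{int}E=D_0$. ∎

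## 3. Proof of Theorem 1

**Necessity.** By continuity of paths, $a\succeq0$ on $S$, hence on $E$. Let $x\in S$ be a nearest point to some $p\notin S$. Put $\varphi(y)=|y-p|^2-|x-p|^2$.

For each $\lambda>0$, the function $\varphi-\lambda\varphi^2$ has a local minimum on $S$ at $x$. With $\mathcal L$ the generator, Itô's formula gives
$$\mathcal L\varphi(x)-\lambda\,\nabla\varphi(x)^\top a(x)\nabla\varphi(x)\ge0 .$$
Letting $\lambda\to\infty$ shows that $a(x)(x-p)=0$.

By Bony's theorem [6], a Lipschitz vector field orthogonal to all such normals $p-x$ leaves $S$ invariant. The flows of $a\xi$ consist of affine maps, so they also preserve $E$. Proposition 4 gives the normal form.

Suppose $a$ is invertible at a point of $S$. Then $k=0$. The orbit of that point under the flows is open, so it lies in $\operatorname{int}E$. Moreover $a\succ0$ throughout $\operatorname{int}E$, by convexity. So all orbits in $\operatorname{int}E$ are open, there is only one, and $S=E$.

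**Existence.** Take the constant drift $b_i=\frac12\sum_j\partial_ja_{ij}$, so that $\mathcal L=\frac12\operatorname{div}(a\nabla\,\cdot\,)$. The SDE with drift $b$ and continuous coefficient $(a^+)^{1/2}$ has a global weak solution. Start it in $\operatorname{int}E$, and let $\tau$ be its exit time.

Let $P$ be the cone of affine functions on $V_0$ that are nonnegative on $D_0$, regarded as functions on $\mathbb R^n$. Put
$$G(x)=\log\int_Pe^{-f(x)}\,df .$$
This function is smooth on $\operatorname{int}E$ and tends to $+\infty$ at $\partial E$ [16, §I.3]. The flow of $a\xi$ acts on $P$ by linear automorphisms, so it changes $G$ by a constant times $t$. Therefore $a\nabla G$ is constant, and $\mathcal LG=0$.

We conclude by McKean's argument. The process $G(X)$ is a continuous local martingale on $[0,\tau)$, so it cannot converge to $+\infty$. Hence $\tau=\infty$. Solutions from boundary points are obtained as weak limits, since the coefficients are continuous and of linear growth. ∎

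## 4. Proof of Theorem 2

**Sufficiency.** Case 1 follows from Theorem 1, and case 3 is realized by a Gaussian process.

In case 2, $a$ depends only on $x$. Take independent nonnegative solutions of
$$x^i_t=1+\int_0^tK(t-s)\,dM^i_s,\qquad d\langle M^i\rangle_t=x^i_t\,dt,$$
which exist by [4, Theorem 6.1]. With an independent Brownian motion $W$ and $\beta_i=(\beta_{ir})_r$, set
$$dM'=\sum_i\beta_i\,dM^i+\Big(a_1(x)-\sum_ix^i\beta_i\beta_i^\top\Big)^{1/2}dW,\qquad w_t=\int_0^tK(t-s)\,dM'_s .$$
Here $a_1$ is the $w$-block of $a$. The matrix under the root is a Schur complement of $a$, so it is positive semidefinite. The pair $(x,w)$ solves (1) with $b=0$.

**Necessity.** Fix a solution, and fix $t_0\in(0,T)$ at which $g_0$ is differentiable. The solution lives in $E=\overline D=\{a\succeq0\}$. Put
$$\Xi_t=\int_0^tb(X_s)\,ds+M_t,\qquad G(s)=g_0(t_0+s)+\int_0^{t_0}K(t_0+s-v)\,d\Xi_v .$$
Then $X_{t_0+\cdot}$ solves (1) with the $\mathcal F_{t_0}$-measurable input curve $G$. We first show that this curve can be steered.

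**Lemma 5.** Let $h$ be bounded, measurable and zero after $t_0$. Suppose $\gamma=g_0+K*h$ maps $[0,t_0]$ into $D$. Then, for every $\eta>0$, the event
$$A=\Big\{\sup_{0\le s\le T-t_0}|G(s)-\gamma(t_0+s)|\le\eta\Big\}$$
has positive probability.

*Proof.* Put $Y_t=\Xi_t-\int_0^th$, and fix $\theta\in((1-\alpha)^+,\frac12)$. For $t_1\le t$, integration by parts gives
$$\Big|\int_0^{t_1}K(t-s)\,dY_s\Big|=\Big|K(t)Y_{t_1}+\int_0^{t_1}K'(t-s)(Y_s-Y_{t_1})\,ds\Big|\le C\|Y\|_{C^\theta[0,t_1]}. \tag{7}$$
So it suffices to show that $\|Y\|_{C^\theta[0,t_0]}$ is arbitrarily small with positive probability.

Choose $\delta>0$ such that the closed $\delta$-neighbourhood of $\gamma([0,t_0])$ lies in $D$. Let $\tau$ be the first time at which $|X-\gamma|\ge\delta$ or $|Y|\ge1$, capped at $t_0$.

For $\lambda>0$, the process $a(X)^{-1}(h-\lambda Y-b(X))$ is bounded on $[0,\tau]$. Girsanov's theorem therefore gives an equivalent measure $\mathbb Q_\lambda$ under which, on $[0,\tau]$,
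$$Y_t=Y^\lambda_t:=\int_0^te^{-\lambda(t-s)}\,d\widetilde M_s .$$
Here $\widetilde M$ is a martingale with bracket $\int1_{s\le\tau}\,a(X_s)\,ds$, and this density is bounded independently of $\lambda$. The Burkholder–Davis–Gundy inequality gives
$$\mathbb E_{\mathbb Q_\lambda}|Y^\lambda_t-Y^\lambda_s|^p\le C_p\,(|t-s|\wedge\lambda^{-1})^{p/2},\qquad p\ge2 .$$
By Kolmogorov's criterion, $\mathbb E_{\mathbb Q_\lambda}\|Y^\lambda\|_{C^\theta[0,t_0]}\to0$ as $\lambda\to\infty$. When this norm is small, (7) and the identity $X-\gamma=K*dY$ force $\tau=t_0$. Equivalence of the measures finishes the proof. ∎

Write $\mathbb E_A$ for expectation given $A$. Suppose that $|G|\le R$ on $[0,r]$ on the event $A$. The usual Burkholder–Davis–Gundy and Gronwall estimates, as in [4, Lemma 3.1], show that for $s\le r$ and $p\ge2$,
$$X_{t_0+s}=G(s)+\int_0^sK(s-v)\,dM_{t_0+v}+O_{L^p}(s^\alpha). \tag{8}$$
The stochastic integral is centered and is $O_{L^p}(s^H)$. The constants depend on $R$, but not on $A$ or $r$.

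We also fix a reference path. Choose $\delta>0$ with $B(g_0(0),2\delta)\subset D$. Choose a polynomial $\pi(t)=O(t^2)$ with $|g_0+\pi-g_0(0)|<\delta$ on $[0,t_0]$. On that interval $\pi=K*h_0$, where $h_0$ is a combination of the bounded functions $t^{j-\alpha}$, $j\ge2$. Extend $h_0$ by zero and put $\gamma_0=g_0+K*h_0$ on $[0,T]$.

### The case $H>\frac12$

If $a$ is not constant, then $E\ne\mathbb R^n$. So there are an affine function $\ell\ge0$ on $E$ and a vector $v$ with $\nabla\ell\cdot v=-3-\sup|\ell(\gamma_0)|$. For small $r>0$, take
$$h=h_0+\frac{v}{\varepsilon K(r)}\,1_{[t_0-\varepsilon,t_0]} .$$
Here $K$ is continuous and increasing, with $K(0)=0$. As $\varepsilon\to0$, the path $\gamma$ converges uniformly to $\gamma_0(t)+v\,K((t-t_0)^+)/K(r)$.

Lemma 5 therefore applies for small $\varepsilon$. It gives an event on which $\ell(G(r))\le-1$ and $G$ is bounded on $[0,r]$ independently of $r$. By (8),
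$$0\le\mathbb E_A\,\ell(X_{t_0+r})\le-1+O(r^\alpha),$$
which is a contradiction.

### The case $H\le\frac12$: tangency

Fix $x\in\partial E$, and put $x_1=\gamma_0(t_0)$. By differentiability at $t_0$, there is $\Lambda>0$ with $|\gamma_0(t)-x_1|\le\Lambda(t_0-t)$ on $[0,t_0]$. Fix $\varepsilon<\min(t_0,\alpha\delta/\Lambda)$. On $[0,t_0]$ define
$$\chi(t)=\big((t-t_0+\varepsilon)^+/\varepsilon\big)^\alpha,\qquad\gamma=\gamma_0+(1-r^\alpha)\,\chi\,(x-x_1).$$
Since $\chi$ is a multiple of $K*1_{[t_0-\varepsilon,t_0]}$, this path comes from a control $h$ that is bounded uniformly in $r$.

The path stays in $D$ on $[0,t_0]$. Indeed, by convexity $D$ contains the ball of radius $(1-\kappa)\delta$ about $x_1+\kappa(x-x_1)$ for $0\le\kappa<1$. On $[t_0-\varepsilon,t_0]$ we have
$$(1-\chi(t))\,\delta\ge\alpha\delta(t_0-t)/\varepsilon\ge\Lambda(t_0-t).$$

Also $\gamma(t_0+s)-\gamma(t_0)=O(s^\alpha)$, because $h$ is bounded and $K$ is nonincreasing. So Lemma 5 gives events $A_r$ on which $|G(s)-x|\le Cr^\alpha$ for $s\le r$.

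Put $\zeta=X_{t_0+r}-x$. By (8) and Itô's isometry, as $r\to0$,
$$\mathbb E_{A_r}\zeta=O(r^\alpha),\qquad\mathbb E_{A_r}|\zeta|^p=O(r^{pH}),\qquad\mathbb E_{A_r}\zeta\zeta^\top=c_Hr^{2H}a(x)+o(r^{2H}), \tag{9}$$
with $c_H>0$.

Let $\ell\ge0$ on $E$ be affine with $\ell(x)=0$. Evaluating $\ell$ at $x+\zeta$, the Cauchy–Schwarz inequality gives
$$\mathbb E_{A_r}\ell^2\le(\mathbb E_{A_r}\ell)^{1/2}(\mathbb E_{A_r}\ell^3)^{1/2}=O(r^{2H+1/4}). \tag{10}$$
By (9), $a(x)\nabla\ell=0$. Bony's theorem now gives (T), and Proposition 4 gives the normal form. Since $D\ne\emptyset$, we have $k=0$. This proves case 1.

### The case $H<\frac12$: the boundary is flat

Let $c\ne0$ be an idempotent of $J$. Let $f\in J\oplus U$ satisfy $c\circ f=f/2$. Regard $c$ and $f$ as linear functions on $\mathbb R^n$. Then $c=c\circ c$ is nonnegative on $E$, and it vanishes at the boundary point $x$ whose $J$-coordinate is $e-c$ and whose other coordinates are zero.

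The Cauchy–Schwarz inequality for $a$ gives, pointwise on $E$,
$$\tfrac14f(\cdot)^2\le c(\cdot)\,(f\circ f)(\cdot).$$
In particular $f(x)=0$. Now (9), (10) and the inequality $\alpha>2H$ give
$$\mathbb E_{A_r}f(x+\zeta)^2\le C\,\mathbb E_{A_r}\big[c(x+\zeta)(1+|\zeta|)\big]=o(r^{2H}).$$
By (9) again, $(f\circ f)(x)=0$.

For $c=e$ and $f\in U$, this says $q(f,f)=0$. So $U=0$. For $f\in J$ it says
$$0=\langle e-c,f\circ f\rangle=\tfrac12|f|^2 .$$
So no idempotent of $J$ has a nonzero $\frac12$-eigenspace. The Peirce decomposition for a Jordan frame [16, Theorem IV.2.1] then gives $J=\mathbb R^p$.

Finally, if the flow of an affine vector field preserves the orthant, its $i$-th component vanishes on $\{x_i=0\}$ and is therefore a multiple of $x_i$. This gives $x_i\circ w_r=\beta_{ir}x_i$. ∎

## 5. Proof of Theorem 3

### The known entries

For $g_0=0$, every integer is admissible, by summing independent copies of $XX^\top$.

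Gindikin's theorem [16, Ch. VII] states that $\det(I+2u)^{-m/2}$, $m>0$, is the Laplace transform of a law on $\mathbb S^n_+$ exactly when $m\in\mathbb N\cup(n-1,\infty)$. Together with the existence and transform formula of the Wishart process [8, 9], this settles $H=\frac12$.

Let $d=1$ and $H<\frac12$. The covariance $\int_0^{s\wedge t}K(s-r)K(t-r)\,dr$ is a multiple of the Green function of the symmetric $(2H+1)$-stable process killed on leaving $(0,\infty)$ [5, Theorem VI.20]. A Gaussian process whose covariance is the Green function of a transient symmetric Markov process has an infinitely divisible square [15]. So every $m>0$ is admissible.

### Plan

The process of Theorem 3 satisfies (F) for every $g_0$ that is differentiable at $t_0$. Indeed, by the Mandelbrot–Van Ness representation, it differs from a multiple of fractional Brownian motion by a process that is $L^2$-smooth on $(0,\infty)$. Moreover,
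$$\operatorname{Cov}(X_{t_0+h}-X_{t_0},X_{t_0})=O(|h|+|h|^{2H})=o(|h|^H),$$
so the conditioning has no effect on the rescaled increments in the limit.

From now on assume (F), with $H\ne\frac12$ and either $d\ge2$ or $H>\frac12$. Let $m$ be admissible. We show that operations preserving admissibility produce *every* covariance matrix. Gindikin's theorem then applies in all dimensions.

### Step 1: closure properties

Let $\mathcal C$ be the class of covariance matrices $C$, of any size, for which $\det(I+2C\operatorname{diag}u)^{-m/2}$, $u\ge0$, is the Laplace transform of a law on an orthant. By the continuity theorem, $\mathcal C$ is closed under limits.

For $C\in\mathcal C$, the transform formula holds for every real vector $u$ such that
$$I+2C^{1/2}(\operatorname{diag}u)C^{1/2}\succ0 . \tag{11}$$
Indeed, along $u^+-su^-$ the formula is analytic for $s\le1$. By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence. So it converges up to $s=1$ and agrees with the formula there.

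Let $\mathcal P$ be the class of symmetric matrices $A$ such that $A+\Delta\succ0$ and $(A+\Delta)^{-1}\in\mathcal C$ for some diagonal matrix $\Delta$. Exponential tilting by $u$ adds $2\operatorname{diag}u$ to the inverse covariance. By (11), the property then holds for every diagonal $\Delta$ with $A+\Delta\succ0$.

Membership in $\mathcal P$ depends only on the off-diagonal entries. The class $\mathcal P$ is closed under:

- limits;
- multiplication by positive scalars, and congruence by diagonal matrices;
- Schur complements with respect to positive definite principal blocks, since these correspond to marginals.

### Step 2: power-law matrices

Put $\beta=2+2H$, $\sigma=\operatorname{sign}(\frac12-H)$ and $\kappa(t)=\sigma|t|^{-\beta}$.

**Lemma 6.** For distinct real $t_i$ and vectors $v_i\in\mathbb R^d$, a matrix with off-diagonal entries $-\kappa(t_i-t_j)\,v_i\cdot v_j$ belongs to $\mathcal P$.

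*Proof.* Tilting (4) by a block diagonal $w\succeq0$ preserves its form and the value of $m$. It replaces $(C,\mathbf g)$ by $((I+2Cw)^{-1}C,(I+2Cw)^{-1}\mathbf g)$. These are the covariance and means of the Gaussian laws reweighted by $e^{-x^\top wx}$.

Let $w$ be a large multiple of a projection and pass to the limit. It follows that admissibility is preserved by conditioning components at given times to vanish. By (F), $m$ is admissible for centered $d$-dimensional fractional Brownian motion.

On $\mathbb Z$, the increments of each component have spectral density $|1-e^{i\xi}|^2f(\xi)$, where
$$f(\xi)=c\sum_{k\in\mathbb Z}|\xi+2\pi k|^{-1-2H}.$$
So a finitely supported sequence $\varphi$ with $\varphi_0=0$ has squared Cameron–Martin norm proportional to $\int|\hat\varphi|^2/f$.

Condition the process to vanish on $\mathbb Z\setminus I$, where $I$ is finite and $0\notin I$. This is a limit of finite conditionings. The Cameron–Martin space becomes the space of sequences supported in $I$. Each component therefore has inverse covariance proportional to $(p_{i-j})_{i,j\in I}$, where $p_n$ are the Fourier coefficients of $1/f$.

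The periodic function $1/f$ is smooth away from $0$. Near $0$ it is proportional to $|\xi|^\gamma/(1+|\xi|^\gamma r(\xi))$, with $\gamma=1+2H$ and $r$ smooth. This equals $|\xi|^\gamma$, plus smooth multiples of $|\xi|^{2\gamma}$ and $|\xi|^{3\gamma}$, plus a $C^4$ function. The Fourier transform of $|\xi|^\gamma$ is $-2\Gamma(\beta)\cos(\pi H)|n|^{-\beta}$, and $\beta<4$. Hence
$$p_n=-c'\kappa(n)(1+o(1)),\qquad c'>0 .$$

We may assume $t_i>0$ and $|v_i|=1$. Take $I=\{\lfloor Nt_i\rfloor\}_i$, and also condition the components orthogonal to $v_i$ at the $i$-th site to vanish. Multiply the resulting inverse covariance by $N^\beta$ and let $N\to\infty$. ∎

### Step 3: neutral clusters

A *source of order $\le k$ at $t$* is a functional
$$\mu(\varphi)=\sum_{j\le k}\varphi^{(j)}(t)\,v_j,\qquad v_j\in\mathbb R^d .$$
Let $\mu,\nu$ be finite sums of sources, with disjoint supports. Define $[\mu,\nu]$ by applying $\mu$ in $s$ and $\nu$ in $t$ to $\kappa(s-t)$, taking scalar products of the coefficients.

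A *$k$-cluster* is a family $\nu_0,\dots,\nu_r$, $r\ge1$, of sources of order $\le k$ at distinct points such that
$$L(y)=\sum_{i<j}[\nu_i,\nu_j](y_i-y_j)^2>0\quad\text{for all nonconstant }y\in\mathbb R^{r+1}.$$
This is an open condition on the coefficients. The cluster is *neutral* if $\sum_i\nu_i$ annihilates all polynomials of degree $\le k$.

**Lemma 7.** A neutral $k$-cluster exists for every $k\ge0$.

*Proof.* **Case A: $H>\frac12$ or $k\ge1$.** Let $T_\pm\varphi$ be the Taylor polynomial of degree $k$ of $\varphi$ at $\pm1$. For a unit vector $v$ and a linear functional $\lambda$ on polynomials, put
$$\nu_0=v\,\lambda T_-,\qquad\nu_1=-v\,\lambda T_+ .$$
This pair is neutral, so we only need $[\nu_0,\nu_1]>0$.

With $s=-1+x$ and $t=1-y$, we have $|s-t|^{-\beta}=(2-x-y)^{-\beta}=\sum c_{ij}x^iy^j$, where all $c_{ij}>0$.

- If $\sigma=-1$, take $\lambda(\varphi)=\varphi(0)$. Then $[\nu_0,\nu_1]=\sum_{i,j\le k}c_{ij}>0$.
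- If $\sigma=1$ and $k\ge1$, take $\lambda(\varphi)=\varphi'(0)$. Then $[\nu_0,\nu_1]=\sum_{i,j\le k}ij\,c_{ij}>0$.

**Case B: $H<\frac12$, $k=0$ and $d\ge2$.** We construct the cluster on a circle and then project it to the line. Identify a plane in $\mathbb R^d$ with $\mathbb C$. For odd $n$ and indices in $\mathbb Z_n$, put
$$\theta_j=2\pi j/n,\qquad w_j=|\sin(\theta_j/2)|^{-\beta},\qquad\Psi(r)=\sum_{j\ne0}w_j(1-\cos r\theta_j).$$

First, $\Psi$ is even and strictly increasing on $\{0,\dots,(n-1)/2\}$. Indeed, $w_j$ is a positive multiple of $\int_0^\infty e^{-s(1-\cos\theta_j)}s^{\beta/2-1}ds$. So $\Psi(r)$ is a positive multiple of
$$\int_0^\infty(\pi_s(0)-\pi_s(r))\,s^{\beta/2-1}ds,$$
where $\pi_s$ is the heat kernel of continuous-time simple random walk on $\mathbb Z_n$. By the reflection principle, $\pi_s(r)$ decreases strictly with the distance from $r$ to $0$.

Second,
$$\frac{\Psi(2)-2\Psi(1)}n=\frac4n\sum_{j\ne0}\frac{\cos\theta_j}{|\sin(\theta_j/2)|^{2H}}\longrightarrow\frac4\pi\int_0^\pi\frac{\cos\theta\,d\theta}{\sin(\theta/2)^{2H}}>0,$$
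because the weight is integrable and decreasing. Fix an odd $n\ge5$ with $\Psi(2)>2\Psi(1)$, and set
$$\omega=\frac{\Psi(1)^2}{\Psi(2)-2\Psi(1)},\qquad\lambda=\Psi(1)+\omega .$$
Then $\lambda^2=\omega(\Psi(2)+\omega)$.

On $\mathbb C^n$ consider the real quadratic form
$$Q(\zeta)=\sum_{i<j}w_{i-j}|\zeta_i-\zeta_j|^2+\omega\sum_j|\zeta_j|^2-\lambda\operatorname{Re}\sum_je^{-2i\theta_j}\zeta_j^2 .$$
For $\zeta_j=\sum_rz_re^{ir\theta_j}$ it becomes
$$Q/n=\sum_r(\Psi(r)+\omega)|z_r|^2-\lambda\operatorname{Re}\sum_rz_rz_{2-r}.$$
This splits into blocks indexed by $\{r,2-r\}$.

- The block $\{1\}$ is $2\lambda(\operatorname{Im}z_1)^2$.
- The block $\{0,2\}$ is $\big|\sqrt\omega\,\bar z_0-\sqrt{\Psi(2)+\omega}\,z_2\big|^2$.
- Every other block is positive definite, since both diagonal coefficients are at least $\lambda$ and one is larger.

Thus $Q\succeq0$, with the three-dimensional kernel
$$\zeta_j=z_0+z_1e^{i\theta_j}+\varrho\,\bar z_0e^{2i\theta_j},\qquad z_0\in\mathbb C,\ z_1\in\mathbb R,$$
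where $\varrho=\sqrt{\omega/(\Psi(2)+\omega)}\in(0,1)$.

Choose a nonzero $\zeta$ in this kernel satisfying the two real linear equations
$$\sum_jv_j=0,\qquad v_j:=|\cos(\theta_j/2)|^{-\beta}\zeta_j .$$
Let $\nu_j$ be the source of order zero with coefficient $v_j$ at $\tan(\theta_j/2)$. Discard those with $\zeta_j=0$; at least two remain. The family is neutral, and the subtraction formula for the tangent gives $[\nu_i,\nu_j]=w_{i-j}\,\zeta_i\cdot\zeta_j$.

Since $\zeta\in\ker Q$, the matrix of the form $y\mapsto Q((y_j\zeta_j)_j)$ has zero row sums. Its off-diagonal entries are $-[\nu_i,\nu_j]$. So this form is $L$, and $L\ge0$.

If $L(y)=0$, then $\zeta'_j=y_j\zeta_j$ lies in $\ker Q$, say with parameters $(z_0',z_1')$. For every $j$,
$$0=\operatorname{Im}(\bar\zeta_j\zeta_j')=(1-\varrho)\operatorname{Im}\big((z_1z_0'-z_1'z_0)e^{-i\theta_j}\big)+(1-\varrho^2)\operatorname{Im}(\bar z_0z_0').$$
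A trigonometric polynomial of degree one with $n\ge3$ zeros vanishes identically. So $(z_0',z_1')$ is a real multiple of $(z_0,z_1)$, and $y$ is constant. ∎

### Step 4: sources of all orders

**Lemma 8.** For any sources $\mu_1,\dots,\mu_n$ at distinct points, a matrix with off-diagonal entries $-[\mu_a,\mu_b]$ belongs to $\mathcal P$.

*Proof.* We use induction on the order, starting from Lemma 6. Assume the claim for order $\le k$. Let $\mu_a$ be located at $t_a$, with coefficients $v_{a,0},\dots,v_{a,k+1}$. By closedness we may assume $v_{a,k+1}\ne0$. We will imitate each $\mu_a$ by a shrinking $k$-cluster.

Take a neutral $k$-cluster with sum $\nu$. It has at least two sites. By Hermite interpolation, the linear map from its coefficients to the moments $(\nu(x^j))_{j\le k+1}$ is onto. A small perturbation therefore makes $\nu(x^{k+1})\ne0$ while keeping a neutral cluster. After applying a multiple of an orthogonal map, this moment is any prescribed nonzero vector.

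A further perturbation of size $O(\varepsilon)$ gives, for each $a$, a cluster $(\nu_{ai})_i$ with
$$\sum_i\nu_{ai}(x^j)=j!\,\varepsilon^{k+1-j}v_{a,j},\qquad j\le k+1 .$$
Its form $L_a$ is positive definite modulo constants, uniformly for small $\varepsilon$.

Put $\nu^\varepsilon_{ai}(\varphi)=\nu_{ai}(\varphi(t_a+\varepsilon\,\cdot))$. These are sources of order $\le k$ near $t_a$, with bounded coefficients. By Taylor's formula,
$$\mu_a^\varepsilon:=\varepsilon^{-k-1}\sum_i\nu^\varepsilon_{ai}=\mu_a+O(\varepsilon)$$
as functionals on $C^{k+2}$ functions near $t_a$.

By the homogeneity of $\kappa$ and the induction hypothesis, the matrix of the quadratic form
$$\varepsilon^{-\beta}\sum_aL_a(y_a)-\sum_{a\ne b}\Big[\sum_iy_{ai}\nu^\varepsilon_{ai},\ \sum_jy_{bj}\nu^\varepsilon_{bj}\Big]$$
belongs to $\mathcal P$. Substitute $y_{ai}=\varepsilon^{-k-1}x_a+z_{ai}$ with $z_{a0}=0$. In these variables:

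- the $xx$ block is $-\sum_{a\ne b}[\mu_a^\varepsilon,\mu_b^\varepsilon]x_ax_b$;
- the $xz$ block is $O(1)$;
- the $zz$ block is bounded below by $c\,\varepsilon^{-\beta}I$ for small $\varepsilon$.

Minimizing over $z$ amounts to taking a Schur complement and rescaling, so the result lies in $\mathcal P$. Its off-diagonal entries are $-[\mu_a^\varepsilon,\mu_b^\varepsilon]+O(\varepsilon^\beta)$. Let $\varepsilon\to0$. ∎

### Step 5: conclusion

Let $A$ be any symmetric matrix with nonzero off-diagonal entries. We construct nonzero sources $\mu_j$ at $t_j=j$ with $-[\mu_i,\mu_j]=A_{ij}$ for $i<j$. All coefficients are taken along one unit vector, so we treat them as scalars. Let $\mu_1$ be any nonzero source.

Suppose $\mu_1,\dots,\mu_{j-1}$ have been chosen. The function $\varphi_i(t)=\mu_i(\kappa(t-\cdot))$ is a nontrivial finite combination of powers $(t-i)^{-\beta-r}$. It is analytic on $(i,\infty)$ and unbounded at $i$.

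These functions are linearly independent near $t=j$. Otherwise, continuing a relation analytically down to its largest index would give a contradiction. Hence their jets at $j$ of some finite order are linearly independent. We can therefore choose $\mu_j$ with $\mu_j(\varphi_i)=-A_{ij}$ for all $i<j$.

By Lemma 8 and closedness, $\mathcal P$ contains every symmetric matrix. So $\mathcal C$ contains every covariance matrix.

Finally, fix $n$. Let $b_r$ range over the vectors $e_i$ and $e_i+e_j$, $i<j$, in $\mathbb R^n$. The matrices $b_rb_r^\top$ form a basis of $\mathbb S^n$. Let $(V_r)$ have the law associated with the Gram matrix $(b_r\cdot b_s)\in\mathcal C$. Define a random symmetric matrix $W$ by $b_r^\top Wb_r=V_r$. By the extension (11),
$$\mathbb E\,e^{-\operatorname{tr}(uW)}=\det(I+2u)^{-m/2}\quad\text{for all }u\succeq0 .$$
This transform is bounded by $1$, so $W\succeq0$ almost surely. Gindikin's theorem gives $m\in\mathbb N$ or $m>n-1$. Since $n$ is arbitrary, $m\in\mathbb N$. ∎
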